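# PL Haefliger spaces and concordances of discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nariman's PL Mather–Thurston theorem expresses the homology of PL homeomorphism groups through the Haefliger space $\overline{B\Gamma}_n$, which for $n\ge3$ was known only to be $n$-connected. We compute its next homotopy groups in terms of smooth concordances of $D^{n-1}$. It follows that Epstein's simplicity question has a positive answer in every dimension $n\ne4,5$. Combined with known results on diffeomorphisms of discs, the computation also shows that the answer is negative for $n=4,5$, and that the PL Haefliger–Thurston conjecture holds exactly when $n\le3$.

## 1. Introduction

All homeomorphisms and germs preserve orientation. We use the following notation.

- $\Gamma_n$ is the étale groupoid of germs of PL homeomorphisms of $\mathbb R^n$.
- $PL_n$ is the simplicial group of PL germs at $0$, and $PL(S^m)$ is the simplicial group of PL homeomorphisms of $S^m$.
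- $\nu\colon B\Gamma_n\to BPL_n$ classifies the normal microbundle. Its homotopy fibre is $\overline{B\Gamma}_n$.
- $P_n$ is the *discrete* group of compactly supported PL homeomorphisms of $\mathbb R^n$.
- $\mathcal C(D^m)$ is the group of *smooth* concordances of $D^m$.

### Previous results

Nariman [N1] proved that the classifying space $\overline{BPL_c(M)}$ of PL foliated products has the homology of a space of compactly supported sections over $M^n$ with fibre $\overline{B\Gamma}_n$. By an argument of Haefliger, this fibre is $n$-connected. The PL Haefliger–Thurston conjecture predicts that it is $2n$-connected [N2]. This holds for $n=1$ by Greenberg [G1], and for $n=2$ by Nariman [N2].

For a compact connected PL manifold $M$, let $PL_0(M,\partial)$ be the discrete group of PL homeomorphisms isotopic to the identity relative to a neighbourhood of $\partial M$. Epstein [E, Theorem 3.1] proved that its commutator subgroup is simple, and asked whether the group itself is simple. The answer is yes in dimension 1 [E] and for oriented surfaces [N2].

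To my knowledge, for $n\ge3$ neither $\pi_{n+1}\overline{B\Gamma}_n$ nor the answer to Epstein's question was known. See [N2] and [NY, Question 9.5].

### New results

Let $j\colon BPL(S^{n-1})\simeq BPL(D^n)\to BPL_n$ take a disc bundle to its interior. Let $W_n$ be its homotopy fibre.

**Theorem A.** *For $n\ge2$ there is a map $\tilde\nu\colon B\Gamma_n\to BPL(S^{n-1})$ with $j\tilde\nu\simeq\nu$. It is $(n+2)$-connected, and it is $(n+4)$-connected if $n\neq5,6$. It induces homomorphisms*
$$\pi_{n+1+i}\,\overline{B\Gamma}_n\longrightarrow\pi_i\,\mathcal C(D^{n-1})$$
*that are bijective for $i=0$ and surjective for $i=1$. If $n\ne5,6$, they are bijective for $i\le2$ and surjective for $i=3$.*

**Theorem B.**

1. *$\overline{B\Gamma}_2$ is $5$-connected and $\overline{B\Gamma}_3$ is $6$-connected.*
2. *For $n=4,5$, both $\pi_{n+1}\overline{B\Gamma}_n$ and $\pi_{n+2}\overline{B\Gamma}_n\otimes\mathbb Q$ are nonzero.*
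3. *For $n\ge6$, $\overline{B\Gamma}_n$ is $(n+1)$-connected but not $(n+2)$-connected. Moreover $\pi_{n+2}\overline{B\Gamma}_n\cong\mathbb Z/2$ for $n\ge12$, and $\pi_{n+4}\overline{B\Gamma}_n\otimes\mathbb Q\ne0$ for $n\ge14$.*

*Thus the PL Haefliger–Thurston conjecture holds if and only if $n\le3$.*

**Theorem C.** *For $n\ge2$ we have $H_1(P_n)\cong\pi_0\,\mathcal C(D^{n-1})$. Furthermore:*

1. *If $n\ne4,5$, then $PL_0(M,\partial)$ is simple for every compact connected PL $n$-manifold $M$.*
2. *If $n=4,5$, then $P_n=PL_0(D^n,\partial)$ surjects onto the nontrivial abelian group $\pi_0\mathrm{Diff}_\partial(D^4)$. It is therefore neither perfect nor simple.*
3. *$H_2(P_n)\cong\mathbb Z/2$ for $n\geq 12$.*

In the next statement, the unknown fibre in Nariman's theorem is replaced by a classical one.

**Corollary D.** *Let $M$ be an oriented PL $n$-manifold, $n\ge2$. Then $\overline{BPL_c(M)}$ maps to the space of compactly supported lifts of the tangent microbundle along $j$. If $n\ne5,6$, this map is bijective on $H_i$ for $i\le3$ and surjective on $H_4$. If $n=5,6$, it is bijective on $H_1$ and surjective on $H_2$.*

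The nonvanishing assertions in B(2) and C(2) use the preprints [KPT] and [Wat], together with [BoW]. Nothing else depends on them.

### Method and credit

Section 3 replaces PL germs by homogeneous ones. This presents $B\Gamma_n$ as a pushout of a cone point and a piecewise projective geometry on $S^{n-1}$. Section 4 proves a Mather–Thurston theorem for that geometry. Section 6 shows that its lowest homotopy groups cancel in the pushout, leaving $BPL(S^{n-1})$.

Recursive descriptions of $B\Gamma_n$ are due to Greenberg [G2]. For $n=2$ our pushout has the form of his free loop space model, which is used in [N2]. The dilation argument is the "centre kills" trick of Quillen and Nesterenko–Suslin. Section 4 combines Gromov's microflexibility with the delooping method of Segal and McDuff; compare [Ku].

## 2. Preliminaries

### Quoted results

**(Q1) PL topology** [Hu, KL, KS]. We use the disc theorem, the Alexander trick, and isotopy extension with parameters in a simplex. Proper PL submersions, microbundles and microbundle pairs over a simplex are trivial. The groups $PL_n$ and $PL(S^m)$ are connected. The simplicial group of compactly supported PL homeomorphisms of $\mathbb R^m$ is contractible. The following restriction maps of simplicial groups are equivalences:

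- from germs along $D^n$ of automorphisms of $(\mathbb R^n,D^n)$ to $PL(S^{n-1})$;
- from germs at $0$ of automorphisms of $(\mathbb R^n,\mathbb R^n_-,0)$ to $PL_{n-1}$;
- from $PL(S^m,x_0)$ to $PL_m$.

**(Q2) Smoothing theory** [BL], [KS, Essay V]. In all dimensions, the pair $(PL_n/SO_n,\,PL_{n-1}/SO_{n-1})$ is $n$-connected, and its $\pi_{n+1+i}$ is $\pi_i\mathcal C(D^{n-1})$.

Comparing stabilisers of a point of the sphere gives $PL(S^{n-1})/SO_n\simeq PL_{n-1}/SO_{n-1}$. Hence
$$W_n\text{ is }n\text{-connected},\qquad \pi_{n+1+i}W_n\cong\pi_i\mathcal C(D^{n-1}).\tag{1}$$

**(Q3) Homology fibrations** [MS], [GJ, IV.5]. Suppose that every map in a diagram of spaces $(X_\beta)_{\beta\in\mathcal I}$ is an integral homology equivalence. Then each $X_\beta$ maps by a homology equivalence to the corresponding homotopy fibre of $\operatorname{hocolim}X\to B\mathcal I$.

### Presheaves

A *presheaf* $X$ is a contravariant functor on compact polyhedra and PL maps. Its homotopy type is that of $X(\Delta^\bullet)$, taking nerves and diagonals if its values are groupoids or simplicial sets. A polyhedron, or a possibly non-Hausdorff PL manifold, defines a presheaf of the same homotopy type. *Stalks* are colimits over the neighbourhoods of a point in a polyhedron.

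**Lemma 2.1.** (a) *If every section of $X$ lies locally in a subpresheaf $X'$, then $X'\to X$ is a weak equivalence.*

(b) *A map of presheaves of simplicial sets that is a homology equivalence on stalks is a homology equivalence.*

*Proof.* (a) Represent a relative homotopy class by a map from a finite ordered simplicial pair. Pullback along affine simplices gives a homotopy of pairs to any iterated barycentric subdivision. A sufficiently fine subdivision lands in $X'$.

(b) The relative homology presheaves $\mathcal H_q$ have zero stalks. On the complex $\mathcal H_q(\Delta^\bullet)$, barycentric subdivision is chain homotopic to the identity, and each element is killed by some iterate. So this complex is acyclic. Apply the spectral sequence of the double complex. ∎

Call a presheaf of sets *glueable* if it is a sheaf for finite covers by closed subpolyhedra. Then $X(\Delta^\bullet)$ is Kan. Call $X\to\Delta^k$ a *microfibration* if, for each map $Q\to\Delta^k$, every lift over a compact subpolyhedron $Q_0\subset Q$ extends over a neighbourhood of $Q_0$.

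**Lemma 2.2.** *A map between glueable microfibrations over $\Delta^k$ is a homology equivalence if it is one on the fibre over every point.*

*Proof.* Let $X^{[p]}(Q)$ be the set of maps $\alpha\colon Q\to\Delta^k$ together with a lift of $\alpha\circ\mathrm{pr}$ over $Q\times\Delta^p$. Contracting $\Delta^p$ shows that $X\simeq X^{[p]}$, so $X\simeq X^{[\bullet]}$.

The stalk of $X^{[\bullet]}$ at $(Q,q)$ is a disjoint union indexed by germs $\alpha$. Restriction to $q$ maps each summand to the fibre over $\alpha(q)$. This map is a trivial Kan fibration, because a lift on $Q\times\partial\Delta^p\cup q\times\Delta^p$ extends to a neighbourhood. Apply Lemma 2.1(b). ∎

## 3. Reduction to homogeneous germs

Write $\Gamma=\Gamma_n$. Let $G$ be the discrete group of PL homeomorphisms of $\mathbb R^n$ that commute with positive scalars. Let $\Lambda\subset\Gamma$ be the open subgroupoid of germs of elements of $G$. Let $\Lambda^\times$ be its restriction to $\mathbb R^n\setminus0$.

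**Proposition 3.1.** *Both maps in*
$$\operatorname{hocolim}\big((\mathbb R^n)_{hG}\leftarrow(\mathbb R^n\setminus0)_{hG}\to B\Lambda^\times\big)\longrightarrow B\Lambda\longrightarrow B\Gamma$$
*are integral homology equivalences.*

*Proof.* We use the following consequence of the small simplices theorem, which needs no separation axiom. If $X=X_0\cup\bigcup U_\alpha$ is an open cover with $U_\alpha\cap U_\beta\subset X_0$ for $\alpha\ne\beta$, then
$$\bigoplus_\alpha C_*(U_\alpha,U_\alpha\cap X_0)\xrightarrow{\ \simeq\ }C_*(X,X_0).\tag{2}$$

**The first map.** The nerve $N_p\Lambda$ is covered by open copies of $\mathbb R^n$ indexed by $G^p$. Distinct copies meet only inside $N_p\Lambda^\times$, since an element of $G$ is determined by its germ at $0$. By (2),
$$G^p\times(\mathbb R^n,\mathbb R^n\setminus0)\to(N_p\Lambda,N_p\Lambda^\times)$$
is a homology equivalence of pairs. Now realise in $p$.

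**A filtration of the nerve.** Put $V_p=(\mathbb R^n)^{p+1}$. Every PL germ is conical about its source. Taking graphs therefore identifies a point of $N_p\Gamma$ with a pair $(w,K)$, where $w\in V_p$ and
$$K=\{(x,g_1x,\dots,g_px):x\in\mathbb R^n\},\qquad g_i\in G.$$
The pair represents the germ of $w+K$ at $w$. Taking germs at all its points embeds the *sheet* $w+K$ as an open subset of $N_p\Gamma$.

Let $L(K)=\{v:K+v=K\}$. This is a linear subspace contained in $K$. For $y\in K$, the tangent cone $T_yK$ satisfies
$$L(T_yK)\supset L(K)+\mathbb Ry,\qquad\text{and}\qquad T_yK=K\ \text{ if }y\in L(K).\tag{3}$$
It follows that $(w,K)\in N_p\Lambda$ if and only if $w\in L(K)$. In particular, a PL germ that commutes with scalars close to $1$ lies in $\Lambda$.

By (3), the set $X^d=\{(w,K):\dim L(K)\ge d\}$ is open. It is the union of $X^{d+1}$ and the sheets with $\dim L(K)=d$. Such a sheet meets $X^{d+1}$ in $w+(K\setminus L(K))$. Two distinct such sheets meet only inside $X^{d+1}$.

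**Translations.** The discrete simplicial group $V_\bullet$ acts on $N_\bullet\Gamma$ by translating graphs. It is contractible, so passing to homotopy orbits does not change the realisation. Thus $H_*(B\Gamma,B\Lambda)$ is the homology of the total complex of the mapping cones
$$\mathcal K_p=\operatorname{Cone}\big(C_*(N_p\Lambda)\to C_*((N_p\Gamma)_{hV_p})\big).$$

The $X^d$ give a finite filtration of $\mathcal K_p$. For fixed $K$, the group $V_p$ permutes the sheets $w+K$ transitively, with stabiliser $L=L(K)$. By (2) and Shapiro's lemma, the graded pieces are sums over $K$ of the cones of
$$C_*(K,K\setminus L)\to C_*(K,K\setminus L)_{hL}.$$
The projection $(K,K\setminus L)\to(K/L,K/L\setminus0)$ is an $L$-invariant homotopy equivalence. This cone therefore has homology
$$\bigoplus_{r\ge1}\textstyle\bigwedge^r_{\mathbb Z}L\otimes H_{*-r}(K/L,K/L\setminus0).\tag{4}$$

**Dilation.** Let $\delta$ be conjugation by $x\mapsto2x$. It sends $(w,K)$ to $(2w,K)$ and multiplies $V_p$ by $2$. The $r$-th summand of (4) is a rational vector space on which $\delta$ acts as $2^r$. So $\delta-1$ is invertible on (4). By the two filtrations, in $d$ and in $p$, it is invertible on $H_*(B\Gamma,B\Lambda)$.

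On the other hand, the germs of $x\mapsto 2x$ give a natural isomorphism from the identity to $\delta$, with values in $\Lambda$. Hence $\delta-1=0$ on $H_*(B\Gamma,B\Lambda)$, and this group vanishes. ∎

## 4. A Mather–Thurston theorem for radial structures

Let $m\ge1$, and give $\mathbb R^{m+1}$ the maximum norm $\|\cdot\|$. Let $S$ be its unit sphere, and put $\pi(u)=u/\|u\|$. Here $G$ and $\Lambda$ refer to $\mathbb R^{m+1}$.

We treat two types of structure at once. A *chart* on an open subset of $Q\times S$ is a PL map $f$ of one of the following kinds.

- **PL type:** $f$ takes values in $\mathbb R^m$, and we put $\bar f=f$.
- **Radial type:** $f$ takes values in $\mathbb R^{m+1}\setminus0$, and we put $\bar f=\pi f$.

We require that locally, for some $\kappa>0$,
$$|\bar f(t,x)-\bar f(t,y)|\ge\kappa|x-y|,\tag{5}$$
and that each slice $\bar f_t$ preserves orientation.

A *structure* is a section of the sheaf of charts modulo postcomposition with germs in $\Gamma_m$ (PL type) or in $\Lambda$ (radial type). Structures pull back along PL maps of $Q$. They also pull back along PL homeomorphisms over $Q$, since these are locally bi-Lipschitz.

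**(U)** *If $Q$ is a point, any two germs of charts differ by a unique germ. So there is exactly one structure.*

This is clear in the PL type. In the radial type, triangulate so that both charts $f,f'$ are affine on simplices. Each chart sends the vertices of an $m$-simplex to a basis. Hence $\lambda f(x)\mapsto\lambda f'(x)$ is a PL germ commuting with scalars close to $1$, and it is the only candidate.

The structure pulled back from a point is called *trivial*. For compact polyhedra $B\subset A\subset S$, let $\mathcal F(A,B)(Q)$ be the set of germs of structures along $Q\times A$ that are trivial near $Q\times B$. Write $\mathcal F(A)=\mathcal F(A,\emptyset)$. By (U), these presheaves are connected. They are glueable, because a chart near $(q,x)$ can be normalised uniquely on the slice over $q$.

Let $U$ be the open top face of $S$, and fix $x_0\notin\bar U$. Identify $S\setminus x_0$ with $\mathbb R^m$ so that $\bar U$ is the cube $I^m$. Put $F=\mathcal F(\{x_0\})$.

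Let $E(Q)$ be the set of PL maps $\sigma\colon Q\to S$ together with a germ of a structure along the graph of $\sigma$. By isotopy extension, $E\to S$ is a bundle of simplicial sets with Kan fibre $F$. The trivial structure gives a section $s_0$. Let $\mathrm{Sec}(A,B)$ be the space of sections over $A$ that equal $s_0$ over $B$. Taking germs gives natural maps $\mathcal F(A,B)\to\mathrm{Sec}(A,B)$.

**Theorem 4.1.** *For either type, $F$ is $m$-connected, and the maps*
$$\mathcal F(I^m,\partial I^m)\to\mathrm{Sec}(I^m,\partial I^m)\simeq\Omega^mF,\qquad\mathcal F(S)\to\mathrm{Sec}(S)$$
*are homology equivalences.*

The PL type is a case of the theorem of [N1]. The radial type is the additional input we need.

**Lemma 4.2.** *Let $Q_0\subset Q$ be compact polyhedra. Suppose that $\beta\in\mathcal F(B)(Q)$ and $\phi\in\mathcal F(A)(Q_0)$ agree in $\mathcal F(B)(Q_0)$. Then, over some neighbourhood $Q_1$ of $Q_0$, they have a common extension in $\mathcal F(A)(Q_1)$.*

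*Proof.* Choose a PL retraction $r$ of a neighbourhood of $Q_0$ onto $Q_0$, and a PL function $d\ge0$ with zero set $Q_0$. For small $Q_1$ there is a PL map $\theta\colon Q_1\times[0,1]\to Q$ with
$$\theta(t,0)=t,\qquad\theta(t,s)=r(t)\ \text{ for }s\ge d(t).$$
Indeed, these formulas define a PL map on a subpolyhedron containing $Q_0\times[0,1]$, and that map extends to a neighbourhood.

Choose an open set $O\supset B$ such that $\beta$ is defined near $Q\times\bar O$ and equals $\phi$ on $Q_0\times O$. Choose a PL function $\mu\colon S\to[0,1]$ that is $0$ near $B$ and $1$ near $S\setminus O$. Put $\rho(t,x)=\theta(t,\varepsilon\mu(x))$.

Replace each chart $f$ of $\beta$ by $f(\rho(t,x),x)$. Finitely many charts suffice, and we may assume each $\bar f$ is Lipschitz. The map $\rho$ is $O(\varepsilon)$-Lipschitz in $x$. So for small $\varepsilon$, (5) holds with constant $\kappa-O(\varepsilon)>0$, and the local degree is unchanged. We obtain a structure on $Q_1\times O$. It equals $\beta$ near $B$ and equals $\phi$ over $Q_0$.

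Shrink $Q_1$ so that $d\le\varepsilon$ on it. Where $\mu=1$, the new structure is $r^*\phi$. Extend it by $r^*\phi$. ∎

For $1\le k\le m$, let $I^k$ be a $k$-dimensional face of $I^m$. Let $J$ be the union of all facets of $I^k$ but one. The omitted facet is denoted $I^{k-1}$.

Let $(A,B,B_0)$ be either $(I^k,\partial I^k,J)$ or $(S,\{x_0\},\emptyset)$. Let $K\subset A\setminus B$ be a smaller concentric cube in the first case, and $I^m$ in the second. Put $N=\overline{A\setminus K}$.

**Lemma 4.3.** (a) *The inclusion $\mathcal F(A,N)\to\mathcal F(A,B)$ is a homology equivalence.*

(b) *$\mathcal F(I^k,J)$ is contractible.*

(c) *$\mathcal F(A,B)$ maps by a homology equivalence to the homotopy fibre of $\mathcal F(A,B_0)\to\mathcal F(B,B_0)$.*

*Proof.* (a) Let $K_1\subset A\setminus N$ and $K_2\subset A\setminus B$ be compact. Expanding $K$ gives a PL isotopy $h_s$ of $S$, starting at the identity, that preserves $A$, is fixed near $B\cup K_1$, and satisfies $h_1(A\setminus N)\supset K_2$.

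The map $h_1^*$ is homotopic to the identity of $\mathcal F(A,B)$. It sends structures supported in $K_2$ into $\mathcal F(A,N)$, and it fixes those supported in $K_1$. Applying it to cycles proves surjectivity. Applying it to bounding chains proves injectivity.

(b) The structures in a finite subcomplex are all trivial on a single neighbourhood $O$ of $J$. Push the free facet inwards by an isotopy $h_s$ of $S$, fixed near $J$, with $h_s(I^k)\subset I^k$ and $h_1(I^k)\subset O$. Pullback along $h_s$ contracts the subcomplex.

(c) Write $X=\mathcal F(A,B_0)$ and $Y=\mathcal F(B,B_0)$. Let $Y'\subset Y$ be the image of $\mathcal F(A,B_0\cup K)$. Apply Lemma 4.2 to $B\cup K\subset A$ with $Q_0$ a point, using (U). It shows that every section of $Y$ lies locally in $Y'$. By Lemma 2.1(a), we may replace $Y$ by $Y'$, and $X$ by the preimage $X'$ of $Y'$.

For $\beta\in Y'(\Delta^p)$, put $X_\beta=\Delta^p\times_YX$. By Lemma 4.2 this is a glueable microfibration over $\Delta^p$. By (U), its fibre over each point is $\mathcal F(A,B)$.

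Choose an extension $\tilde\beta$ of $\beta$ that is trivial near $K$. Define
$$\Delta^p\times\mathcal F(A,N)\to X_\beta$$
by using $\tilde\beta$ near $N$ and the given structure near $K$. On each fibre this is the inclusion in (a). By Lemma 2.2 it is a homology equivalence. Hence so is the inclusion of each fibre into $X_\beta$.

Now let $\beta$ range over the category of simplices of $Y'$, with all PL maps over $Y'$ as morphisms. Every map between the $X_\beta$ is a homology equivalence. The map $X'\to Y'$ is equivalent to $\operatorname{hocolim}X_\beta\to\operatorname{hocolim}\Delta^p$. Indeed, after evaluation on any simplex, the fibres of the two comparison maps are nerves of categories with initial objects. Apply (Q3). ∎

*Proof of Theorem 4.1.* Put $\mathcal F_k=\mathcal F(I^k,\partial I^k)$. Let $a_k\colon\mathcal F_k\to\mathrm{Sec}(I^k,\partial I^k)\simeq\Omega^kF$ be the natural map. Then $a_0$ is an isomorphism.

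We have $\mathcal F(\partial I^k,J)=\mathcal F_{k-1}$. So Lemma 4.3(b,c) gives homology equivalences $\mathcal F_k\to\Omega\mathcal F_{k-1}$ for $1\le k\le m$. They are compatible with the corresponding equivalences of section spaces. Since $\mathcal F_k$ is connected, $\mathcal F_{k-1}$ is simply connected.

If $a_{k-1}$ is a weak equivalence, then $a_k$ is a homology equivalence. If also $k<m$, then $\Omega^kF$ is a connected loop space with $H_1=0$. Both sides are then simply connected, so $a_k$ is a weak equivalence. By induction, $a_m$ is a homology equivalence. Also $\Omega^kF$ is connected for every $k\le m$, so $F$ is $m$-connected.

In the second case of Lemma 4.3 we have $\mathcal F(S,N)=\mathcal F_m$. By part (a), $\mathcal F(S,x_0)\to\mathrm{Sec}(S,x_0)$ is a homology equivalence. Part (c) and the Serre spectral sequence over $F$ give the last assertion. ∎

From now on we distinguish the two types by the superscripts $\mathrm{PL}$ and $\mathrm{rad}$.

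Let $\mathsf M(\Delta^k)$ be the following groupoid. Its objects are PL maps $\sigma\colon\Delta^k\to\mathbb R^m$. Its morphisms are germs of PL homeomorphisms over $\Delta^k$ carrying one graph to another. Then $\mathsf M\simeq BPL_m$, and $\nu$ is the evident functor $\Gamma_m\to\mathsf M$.

By (U), $\Gamma_m$ embeds fully faithfully in the groupoid of objects of $\mathsf M$ equipped with a germ of a structure of PL type. The latter groupoid models $(F^{\rm PL})_{hPL_m}$. The essential image consists of the structures that admit a single chart. So Lemma 2.1(a) gives
$$B\Gamma_m\simeq(F^{\rm PL})_{hPL_m},\qquad\overline{B\Gamma}_m\simeq F^{\rm PL}.\tag{6}$$

## 5. Star-shaped hypersurfaces

Put $n=m+1$. A *star* over $Q$ is a polyhedron of the form
$$\Sigma=\{(t,R(t,v)v):t\in Q,\ v\in S\}\subset Q\times\mathbb R^n,$$
where $R$ is positive and Lipschitz. It bounds a polyhedron $D_\Sigma$. Stars form a presheaf $\mathrm{St}$, on which $G$ acts.

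Let $\mathrm{St}_c$ consist of the stars with $R=1$ near $Q\times(S\setminus U)$. Let $G_c\subset G$ consist of the elements that are the identity near $S\setminus U$. Homogeneous extension from $U\cong\mathbb R^m$ embeds $P_m$ in $G_c$.

**Lemma 5.1.** (a) *$\mathrm{St}$ and $\mathrm{St}_c$ are contractible.*

(b) *Every star over $\Delta^k$ is the image of $\Delta^k\times S$ under a PL automorphism of $\Delta^k\times\mathbb R^n$ over $\Delta^k$.*

(c) *Every PL trivialisation $f\colon\Delta^k\times S\to\Sigma$ of a star is a radial chart. Every radial structure on $\Delta^k\times S$ comes from such an $f$, which is unique up to a unique element of $G$.*

(d) *$\mathcal F^{\rm rad}(I^m,\partial I^m)\simeq BG_c$ and $\mathcal F^{\rm PL}(I^m,\partial I^m)\simeq BP_m$.*

*Proof.* (a) Use
$$R^s=\max\big(1-s,\min(R,1+s)\big),\qquad s\ge0.\tag{7}$$
The region it bounds is obtained from $D_\Sigma$ by intersection and union with cubes. So this is a polyhedral family, including in the parameter $s$. We have $R^0=1$. On any finite subcomplex, $R^s=R$ for large $s$.

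(b) Fix $(t_0,u_0)\in\Sigma$. For $u$ near $u_0$ and small $s$, we have $\|u+su_0\|=\|u\|+s\|u_0\|$ and
$$\pi(u+su_0)-\pi(u)=s\,\frac{u_0-\|u_0\|\pi(u)}{\|u\|+s\|u_0\|}.$$
The numerator tends to $0$ as $u\to u_0$. Since $R$ is Lipschitz, $\|u\|-R(t,\pi u)$ is strictly increasing in the direction $u_0$ near $(t_0,u_0)$. So $\Sigma$ is locally the graph of a continuous function over $\Delta^k\times(\mathbb R^n/\mathbb Ru_0)$. This function is PL, because its graph is a polyhedron. The pair $(\Delta^k\times\mathbb R^n,\Sigma)$ is thus locally a product over $\Delta^k$.

By (Q1) it remains to treat a single fibre. Triangulate it so that each simplex lies in the cone on a face of $S$. Send each vertex $v$ to $\pi(v)$ and extend linearly on cones. This element of $G$ carries the fibre to $S$.

(c) The map $f$ and the radial projection $\Sigma\to\Delta^k\times S$ are bi-Lipschitz. This gives (5).

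Conversely, take a structure and a point $q\in\Delta^k$. By (U), the structure has a unique chart near $q\times S$ whose slice $f_q$ is the inclusion. For $t$ near $q$, the map $\bar f_t$ is a covering of degree one, hence a homeomorphism. By (U) and compactness of $S$, any two charts with this last property differ by a unique, locally constant, element of $G$. Their germs therefore form a principal $G$-covering of $\Delta^k$, which has a section $f$. The image of $f$ is the star with $R(t,\bar f_tx)=\|f_tx\|$. This $R$ is Lipschitz by (5).

(d) Let $\mathcal T$ be the simplicial set of trivialisations of stars that equal the inclusion near $S\setminus U$. The proof of (c) gives $\mathcal F^{\rm rad}(I^m,\partial I^m)=G_c\backslash\mathcal T$, and the action is free.

By (b), the disc theorem and isotopy extension, every star in $\mathrm{St}_c(\Delta^k)$ has such a trivialisation. So $\mathcal T\to\mathrm{St}_c$ is a principal bundle for the simplicial group of compactly supported PL homeomorphisms of $U$. That group is contractible, so $\mathcal T$ is contractible by (a).

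In the PL type, the same covering argument identifies $\mathcal F^{\rm PL}(I^m,\partial I^m)$ with the quotient of that contractible simplicial group by $P_m$. ∎

Together with Theorem 4.1 and (6), this gives
$$H_*(P_m)\cong H_*(\Omega^m\overline{B\Gamma}_m),\qquad H_1(P_m)\cong\pi_{m+1}\overline{B\Gamma}_m,\qquad H_1(G_c)\cong\pi_{m+1}F^{\rm rad}.\tag{8}$$

**Lemma 5.2.** *The map $H_1(P_m)\to H_1(G_c)$ is surjective. Hence, if $P_m$ is perfect, $F^{\rm rad}$ is $(m+1)$-connected.*

*Proof.* Let $\tau$ be a triangulation of $\bar U$, let $v$ be a vertex whose closed simplicial star lies in $U$, and let $\lambda>0$. Define $s(\tau,v,\lambda)\in G_c$ to multiply $v$ by $\lambda$, fix the other vertices, and be linear on the cone over each simplex.

*These elements and $P_m$ generate $G_c$.* Given $g\in G_c$, choose $\tau$ so that $g$ is linear on its cones and is the identity on every simplex meeting $\partial U$. Let $\lambda_v>0$ be the last coordinate of $g(v)$. Then $g\prod_vs(\tau,v,\lambda_v^{-1})$ preserves the last coordinate, so it lies in $P_m$.

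*For fixed $\lambda$, they are all conjugate.* Take two pairs $(\tau,v)$ and $(\tau',v')$. Choose a PL homeomorphism between the links whose cone preserves orientation. By the disc theorem, this cone extends to some $h\in P_m$. For $a\ge0$ and $y$ a nonnegative multiple of a point of the link, we have $h(av+y)=av'+h(y)$. Hence $h$ conjugates $s(\tau,v,\lambda)$ to $s(\tau',v',\lambda)$. Call their common homology class $e_\lambda$.

*This class is zero.* Take an edge $vw$ such that the closed stars of both ends lie in $U$. Let $\tau'$ be the stellar subdivision at its midpoint $z$. Comparing values on the vertices of $\tau'$ gives
$$s(\tau,v,\lambda)\,s(\tau,w,\lambda)=s(\tau',v,\lambda)\,s(\tau',w,\lambda)\,s(\tau',z,\lambda).$$
So $2e_\lambda=3e_\lambda$. ∎

## 6. Proof of Theorem A

In this section $n=m+1\ge2$, and $\mathcal F$, $F$, $E$ are of radial type. Define
$$Y=\operatorname{hocolim}\big(\mathcal F(S)\xleftarrow{\ \mathrm{pr}\ }\mathcal F(S)\times S\xrightarrow{\ \mathrm{germ}\ }E\big).$$
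The simplicial group $PL(S)$ acts on $Y$.

**Proposition 6.1.** *There is a homotopy commutative square*
$$\begin{array}{ccc}Y_{hPL(S)}&\longrightarrow&B\Gamma_n\\ \downarrow&&\downarrow{\scriptstyle\nu}\\ BPL(S)&\xrightarrow{\ j\ }&BPL_n\end{array}$$
*whose left map is the Borel projection and whose top map is a homology equivalence.*

*Proof.* Consider three kinds of object over $\Delta^k$.

- (A) A star $\Sigma$ with a PL section $\sigma$ of $\Sigma$.
- (B) A star $\Sigma$ with a PL section $\sigma$ of $D_\Sigma$.
- (C) A PL map $\sigma\colon\Delta^k\to\mathbb R^n\setminus0$, with a germ along $\sigma$ of a polyhedral radial Lipschitz graph $\Sigma$ containing $\sigma$.

We make each kind into a simplicial groupoid in three ways.

- **Flat morphisms** give $\mathsf A,\mathsf B,\mathsf C$. They are elements of $G$ for (A) and (B), and PL maps $\Delta^k\to\Lambda^\times$ for (C), carrying one object to the other.
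- **Ambient morphisms** give $\mathsf A',\mathsf B',\mathsf C'$. They are germs of PL homeomorphisms over $\Delta^k$ respecting $\sigma$, $\Sigma$ and the inner side of $\Sigma$. Germs are taken along $D_\Sigma$ for (A) and (B), and along $\sigma$ for (C).
- **Intrinsic morphisms** give $\mathsf A'',\mathsf B'',\mathsf C''$. They are PL homeomorphisms between the hypersurfaces over $\Delta^k$, or germs of these for (C). They must respect $\sigma$ for (A) and (C), and they ignore $\sigma$ for (B).

We obtain maps of spans from $\mathsf B\leftarrow\mathsf A\to\mathsf C$ to its primed and doubly primed versions. Let $Z\to Z'\to Z''$ be the homotopy pushouts. Taking germs along $\sigma$ and forgetting $\Sigma$ gives maps $Z\to B\Gamma_n$ and $Z'\to\mathsf M\simeq BPL_n$. These commute strictly with $\nu$.

**Step 1: $Z\to B\Gamma_n$ is a homology equivalence.** By Lemma 5.1(a,b), the objects of kinds (A) and (B) form bundles over the contractible space $\mathrm{St}$, with fibres $S$ and $D^n$. So forgetting $\Sigma$ gives
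$$\mathsf A\simeq(\mathbb R^n\setminus0)_{hG},\qquad\mathsf B\simeq(\mathbb R^n)_{hG}.$$

For kind (C), use (7) with $\|\sigma(t)\|$ in place of $1$, for $s\in[0,1]$. At $s=1$ the germ is unchanged. At $s=0$ it is the germ of $\{\|u\|=\|\sigma(t)\|\}$. This is a fibrewise deformation retraction of the presheaf of objects onto $\mathbb R^n\setminus0$. Pulling it back to each $N_p\Lambda^\times$ shows that $\mathsf C\simeq B\Lambda^\times$. Now apply Proposition 3.1.

**Step 2: $Z'\simeq Z''\simeq BPL(S)$, and $Z'\to BPL_n$ is $j$.** Stars over a simplex are trivial by Lemma 5.1(b). The local part of that proof shows that objects of kind (C) are microbundle pairs, so they too are trivial.

The first two equivalences in (Q1) now show that $\mathsf A'\to\mathsf A''$, $\mathsf B'\to\mathsf B''$ and $\mathsf C'\to\mathsf C''$ are equivalences. The third shows that
$$\mathsf A''\simeq BPL(S,x_0)\to BPL_m\simeq\mathsf C''$$
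is an equivalence. Therefore $\mathsf B'\simeq Z'\simeq Z''\simeq\mathsf B''\simeq BPL(S)$. On $\mathsf B'$, the map to $BPL_n$ takes the vertical microbundle of a disc bundle along a section. This is $j$.

**Step 3: identifying $Z\to Z''$.** Form $\mathsf A^\sharp,\mathsf B^\sharp,\mathsf C^\sharp$ from the intrinsic groupoids by adding a radial structure on $\Sigma$ (a germ, for (C)), which morphisms must preserve. Form $\mathsf E^\sharp$ from $\mathsf A''$ by adding only a germ of a structure along $\sigma$. Trivialising gives
$$\mathsf B^\sharp\simeq\mathcal F(S)_{hPL(S)},\qquad\mathsf A^\sharp\simeq(\mathcal F(S)\times S)_{hPL(S)},$$
$$\mathsf E^\sharp\simeq E_{hPL(S)}\simeq F_{hPL(S,x_0)},\qquad\mathsf C^\sharp\simeq F_{hPL_m}.$$
The map $\mathsf A^\sharp\to\mathsf C^\sharp$ factors through $\mathsf E^\sharp$, and $\mathsf E^\sharp\to\mathsf C^\sharp$ is an equivalence by (Q1). So the homotopy pushout $Z^\sharp$ of $\mathsf B^\sharp\leftarrow\mathsf A^\sharp\to\mathsf C^\sharp$ is $Y_{hPL(S)}$, and $Z^\sharp\to Z''$ is the Borel projection.

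The projection $\Sigma\to\mathbb R^n$ is a radial chart, so $Z\to Z''$ factors through $Z^\sharp$. We check that $Z\to Z^\sharp$ is an equivalence on each term.

- The functor $\mathsf A\to\mathsf A^\sharp$ is an equivalence of groupoids in each degree, by Lemma 5.1(c).
- The same lemma identifies $\mathsf B^\sharp$ with $\mathrm{St}_{hG}$. The map $\mathsf B\to\mathrm{St}_{hG}$ forgets the contractible choice of $\sigma$.
- The functor $\mathsf C\to\mathsf C^\sharp$ is fully faithful by (U). Its essential image consists of the structures that admit a single chart, since by (5) the image of a chart is locally a radial Lipschitz graph. Lemma 2.1(a) applies as in (6). ∎

**Proposition 6.2.** *If $F$ is $(m+c-1)$-connected with $c\ge1$, then $\tilde H_i(Y)=0$ for $i\le m+2c$.*

*Proof.* By Theorem 4.1 we may replace $\mathcal F(S)$ by $X=\mathrm{Sec}(S)$. Let
$$e_q\colon H_q(X)\to H_{q+m}(E),\qquad e_q(a)=\mathrm{ev}_*(a\times[S]).$$
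The Mayer–Vietoris sequence reduces to
$$H_{i-m}(X)\xrightarrow{e}\tilde H_i(E)\to\tilde H_i(Y)\to H_{i-m-1}(X)\xrightarrow{e}\tilde H_{i-1}(E).$$
The space $E$ is $(m-1)$-connected. So it suffices to show that $e_q$ is bijective for $q<2c$ and surjective for $q=2c$. The point $s_0\in X$ accounts for the split summand $H_m(s_0S)$. We may therefore consider instead the maps $H_q(X,s_0)\to H_{q+m}(E,s_0S)$.

Write $S=D\cup D'$ as a union of complementary discs. Put $\Omega=\mathrm{Sec}(S,D)\simeq\Omega^mF$ and $E_0=E|_{D'}\cup s_0S$. Then $e$ maps the long exact sequence of $(X,\Omega,s_0)$ to that of $(E,E_0,s_0S)$. We examine the other two maps in this ladder.

The first is
$$\tilde H_q(\Omega)\to H_{q+m}(E_0,s_0S)\cong\tilde H_{q+m}(F).$$
It is induced by the counit $\Sigma^m\Omega^mF\to F$. For an $r$-connected space $T$, the map $\Sigma\Omega T\to T$ is $(2r+1)$-connected. Since $\Omega^{m-1}F$ is $c$-connected, iteration shows that the counit is $(m+2c)$-connected. So the first map is bijective for $q<2c$ and surjective for $q=2c$.

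The second is
$$H_q(X,\Omega)\to H_{q+m}(E,E_0)\cong H_{q+m}\big((F,*)\times(D,\partial D)\big)\cong\tilde H_q(F).$$
It is induced by the fibration $X\to\mathrm{Sec}(D)\simeq F$, whose fibre $\Omega$ is $(c-1)$-connected. By the Serre spectral sequence it is bijective for $q\le m+2c-1$, and so for $q\le2c$.

The five lemma finishes the proof. ∎

*Proof of Theorem A.* The spaces $BPL(S)$ and $BPL_n$ are simply connected. By obstruction theory, maps into them extend over homology equivalences, uniquely up to homotopy. So Proposition 6.1 gives $\tilde\nu\colon B\Gamma_n\to BPL(S)$ with $j\tilde\nu\simeq\nu$.

Suppose that $F$ is $(m+c-1)$-connected. By Proposition 6.2 and the Serre spectral sequence, the relative homology of $\tilde\nu$ vanishes through degree $m+2c+1=n+2c$. The space $B\Gamma_n$ is simply connected, by (6) and Theorem 4.1. Hence
$$\tilde\nu\ \text{ and the induced map }\ \overline{B\Gamma}_n\to W_n\ \text{ are }(n+2c)\text{-connected.}$$

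By Theorem 4.1 we may always take $c=1$. With (1) and (8), this gives
$$H_1(P_n)\cong\pi_{n+1}\overline{B\Gamma}_n\cong\pi_0\mathcal C(D^{n-1})\qquad(n\ge2).\tag{9}$$

The spaces $\mathcal C(D^1)$ and $\mathcal C(D^2)$ are contractible, by Smale and Hatcher [Ha]. The space $\mathcal C(D^d)$ is connected for $d\ge5$, by Cerf [Ce]. The group $P_1$ is perfect [E]. So $P_m$ is perfect whenever $m\ne4,5$.

By Lemma 5.2 we may therefore take $c=2$ whenever $n\ne5,6$. The statements about homotopy groups follow from (1). ∎

## 7. Consequences

We use the following results on concordances.

**(C1) Stable range.** The stabilisation $\mathcal C(D^d)\to\mathcal C(D^{d+1})$ is $k$-connected when $d\ge\max(2k+7,3k+4)$ [I]. The colimit $\mathcal C_\infty$ is $\Omega^2\mathrm{Wh}^{\rm Diff}(*)$ [WJR]. It has $\pi_1\mathcal C_\infty=\mathbb Z/2$ and $\pi_3\mathcal C_\infty\otimes\mathbb Q=\mathbb Q$ [BW, R].

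**(C2) Hatcher's construction.** The Hatcher–Waldhausen map $\mathrm G/\mathrm O\to B\mathcal C_\infty$ [Wal, §3] is an isomorphism on $\pi_2\cong\mathbb Z/2$ [BW, R]. Here $\mathrm G$ denotes the stable self-equivalences of spheres.

On a family of degree-one maps $f_t\colon S^r\to S^r$, this map gives the following family of $h$-cobordisms on $D^{r+q}$, for $q$ large. First attach a trivial $r$-handle. Then attach an $(r+1)$-handle along framed embeddings $S^r\to S^r\times\mathbb R^q$ that lift $f_t$.

**(C3) Dimension four.** We have $\pi_1\mathrm{Diff}_\partial(D^4)\otimes\mathbb Q\ne0$ and $\pi_1\mathcal C(D^4)\otimes\mathbb Q\ne0$ [Wat, BoW]. Also $\pi_0\mathrm{Diff}_\partial(D^4)\ne0$, by Kang, Park and Taniguchi [KPT].

**Lemma 7.1.** *$\pi_1\mathcal C(D^d)\ne0$ for every $d\ge5$.*

*Proof.* For $d\ge9$ this already follows from (C1). In general, it suffices to realise the class in (C2) on $D^5$, since its stabilisations are then all nonzero.

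The generator of $\pi_2(\mathrm G/\mathrm O)$ comes from $\eta^2\in\pi_2\mathrm G$. This in turn comes from $\pi_4S^2=\pi_2(\Omega^2_1S^2)$. Represent it by a smooth family of degree-one maps $f_t\colon S^2\to S^2$, $t\in S^2$. The maps
$$S^2\to S^2\times\mathbb R^3,\qquad x\mapsto(f_t(x),x),$$
are embeddings that lift $f_t$. Their normal bundle over $S^2\times S^2$ is $f^*(TS^2\oplus\mathbb R)$, which is trivial. The stable oriented framing is unique, because $\pi_2SO=\pi_4SO=0$.

So the construction can be performed with $r=2$ and $q=3$. It gives an element of $\pi_2B\mathcal C(D^5)$ whose stable image is nonzero. ∎

*Proof of Theorem B.* (1) This follows from Theorem A and the contractibility of $\mathcal C(D^1)$ and $\mathcal C(D^2)$.

(2) Since $\mathrm{Diff}_\partial(D^3)$ is contractible [Ha], we have $\mathcal C(D^3)\simeq\mathrm{Diff}_\partial(D^4)$. Every diffeomorphism of $S^4$ extends over $D^5$, by $\Theta_5=0$ [KM] and the $h$-cobordism theorem. Hence $\pi_0\mathcal C(D^4)\to\pi_0\mathrm{Diff}_\partial(D^4)$ is surjective. Now apply Theorem A and (C3).

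(3) Cerf's theorem and (9) give $(n+1)$-connectedness. Surjectivity for $i=1$ in Theorem A, together with Lemma 7.1, gives $\pi_{n+2}\overline{B\Gamma}_n\ne0$. The last two assertions follow from Theorem A and (C1), with $k=2$ and $k=3$ respectively.

Finally, $n+2\le2n$ for $n\geq4$, so the conjecture fails there. It holds for $n=2,3$ by part (1), and for $n=1$ by [G1]. ∎

*Proof of Theorem C.* The formula for $H_1(P_n)$ is (9).

(1) For $n\ne4,5$, the group $P_n$ is perfect. By PL fragmentation [Hu, Theorem 6.2], $PL_0(M,\partial)$ is generated by copies of $P_n$ supported in balls. It is therefore perfect. Its commutator subgroup is simple [E], so it is simple.

(2) The proof of Theorem B(2) shows that $\pi_0\mathcal C(D^3)$ and $\pi_0\mathcal C(D^4)$ both surject onto $\pi_0\mathrm{Diff}_\partial(D^4)$. This group is nontrivial by (C3).

(3) By (8), Theorem B(3) and the Hurewicz theorem, $H_2(P_n)\cong\pi_{n+2}\overline{B\Gamma}_n\cong\mathbb Z/2$. ∎

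*Proof of Corollary D.* Compose Nariman's homology equivalence [N1] with the map of section spaces induced by $\tilde\nu$. Over an $n$-manifold, a fibrewise $(n+2c)$-connected map induces a $2c$-connected map on compactly supported sections. ∎
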